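\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarks,bookmarksnumbered]{hyperref}

\numberwithin{equation}{section}

\newcommand{\car}{\curvearrowright}
\newcommand{\ovt}{\mathbin{\bar\otimes}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Heis}{\operatorname{Heis}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\id}{\operatorname{id}}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Cartan subalgebras do not pass to tensor factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a tensor factor of a II$_1$ factor with a Cartan subalgebra need not have a Cartan subalgebra. More precisely, we construct a full II$_1$ factor whose $n$-th tensor power has a Cartan subalgebra if and only if $n$ is even. We also find a group measure space factor of the form $P\ovt R$, where $R$ is the hyperfinite II$_1$ factor and $P$ has no Cartan subalgebra. The proofs rest on a classification of the Cartan subalgebras of a class of crossed products. As a further consequence, $(L^\infty(X)\rtimes\Gamma)\ovt R$ has a unique Cartan subalgebra up to automorphism, for every free strongly ergodic probability measure preserving action of a product of non-elementary hyperbolic groups.
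\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
A {\it Cartan subalgebra} of a II$_1$ factor is a maximal abelian subalgebra whose normalizer generates the factor. The basic example is $L^\infty(X)\subset L^\infty(X)\rtimes\Gamma$, where $\Gamma\car (X,\mu)$ is a free ergodic probability measure preserving (pmp) action. By a theorem of J. Feldman and C. Moore \cite{FM77}, a separable II$_1$ factor has a Cartan subalgebra exactly when it comes from a countable pmp equivalence relation and a scalar $2$-cocycle. The hyperfinite II$_1$ factor $R$ has one Cartan subalgebra up to automorphism \cite{CFW81}, whereas a non-amenable factor may have several \cite{CJ82}. D. Voiculescu proved that the free group factors have none \cite{Vo95}. Far-reaching absence and uniqueness theorems were later obtained through S. Popa's deformation/rigidity theory, notably in \cite{OP07,PV11,PV12}.

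The tensor product of two Cartan subalgebras is a Cartan subalgebra. This paper is concerned with the converse.

\smallskip
{\bf Question.} Let $M$ and $N$ be II$_1$ factors such that $M\ovt N$ has a Cartan subalgebra. Must $M$ have a Cartan subalgebra?
\smallskip

We know of no printed attribution for this question. It has a positive answer in many cases. N. Ozawa and S. Popa showed that $L(\mathbb F_n)\ovt N$, $n\geq 2$, has no Cartan subalgebra if $N$ has the complete metric approximation property \cite{OP07}, and S. Popa and S. Vaes removed the assumption on $N$ \cite{PV11}. Y. Isono proved the analogous result for free quantum group factors \cite{Is16}. For free ergodic pmp actions of relatively strongly solid groups, P. Spaas described the Cartan subalgebras of $M\ovt (L^\infty(X)\rtimes\Gamma)$ by measurable fields of Cartan subalgebras of $M$ \cite{Sp17}. A. Ioana and P. Spaas showed that if $N$ has a Cartan subalgebra which asymptotically contains all central sequences, then every non-McDuff II$_1$ factor $M$ with $M\ovt R\cong N\ovt R$ has a Cartan subalgebra \cite[Theorem A]{IS18}.

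The work closest to ours in method is that of D. Drimbe \cite{Dr19}. He proved that if $\Gamma$ is a product of icc hyperbolic groups with property (T), then every tensor product decomposition of a group measure space factor $L^\infty(X)\rtimes\Gamma$ comes from a product decomposition of the action. In particular, both tensor factors inherit a Cartan subalgebra. To our knowledge, the general question has remained open, even for $N=M$ and for $N=R$.

\subsection{Statement of the main results}
We answer the question negatively in both of these cases. Recall that a II$_1$ factor is {\it full} if it has no non-trivial central sequences, and {\it prime} if it is not a tensor product of two II$_1$ factors. The symmetric difference $J_1\triangle\cdots\triangle J_n$ consists of the points which belong to $J_t$ for an odd number of indices $t$.

\begin{main}\label{A}
There exist separable, full, prime II$_1$ factors $M_J$, indexed by the infinite sets $J\subset\mathbb N$, with the following properties. Let $n\geq 1$, let $J_1,\dots,J_n\subset\mathbb N$ be infinite sets, not necessarily distinct, and put $M=M_{J_1}\ovt\cdots\ovt M_{J_n}$.
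\begin{enumerate}
\item $M$ has a Cartan subalgebra if and only if $J_1\triangle\cdots\triangle J_n$ is finite.
\item $M\ovt R$ has a Cartan subalgebra.
\item Whenever $M=P_1\ovt P_2$ with $P_1,P_2$ of type II$_1$, there is a partition $T_1\sqcup T_2=\{1,\dots,n\}$ into non-empty sets such that $P_i$ is stably isomorphic to $\bar\otimes_{t\in T_i}M_{J_t}$, for $i=1,2$.
\end{enumerate}
\end{main}

\begin{mcor}\label{B}
The following hold:
\begin{enumerate}
\item There is a full II$_1$ factor $M$ such that $M^{\bar\otimes n}$ has a Cartan subalgebra if and only if $n$ is even.
\item For every $n\geq 2$, there is a tensor product $M$ of $n$ full prime II$_1$ factors such that $M$ has a Cartan subalgebra, while in every decomposition $M=P_1\ovt P_2$ into II$_1$ factors neither $P_1$ nor $P_2$ has one.
\end{enumerate}
\end{mcor}

The answer remains negative for group measure space factors. The next result shows that the inheritance of Cartan subalgebras found in \cite{Dr19} can fail for a product of two groups, one of which is amenable.

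\begin{main}\label{C}
There exist a countable locally finite group $\Lambda$, a free ergodic pmp action $\mathbb F_2\times\Lambda\car (Y,\nu)$ and a II$_1$ factor $P$ without Cartan subalgebras such that
$$L^\infty(Y)\rtimes(\mathbb F_2\times\Lambda)\cong P\ovt R.$$
\end{main}

All our examples come from one construction, which we describe before stating the main technical result.

{\bf The factors $M(c,\alpha)$.} Let $\Gamma\car (X,\mu)$ be a free ergodic pmp action of a countable group. Let $K$ be a compact metrizable group, with its Haar probability measure, and let $c:\Gamma\times X\to K$ be a measurable cocycle. The {\it skew product} is the action $\Gamma\car X\times K$ given by $g(x,k)=(gx,c(g,x)k)$. Given a continuous action $\alpha:K\car R$, we let $\Gamma$ act on $L^\infty(X)\ovt R=L^\infty(X,R)$ by
$$\sigma_g(f)(gx)=\alpha_{c(g,x)}(f(x)),$$
and we put $M(c,\alpha)=(L^\infty(X)\ovt R)\rtimes_\sigma\Gamma$. We call a subalgebra $A\subset R$ {\it weakly $\alpha$-invariant} if $\alpha_k(A)$ is unitarily conjugate to $A$ in $R$, for every $k\in K$.

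\begin{main}\label{D}
Let $\Gamma$ be a product of $n\geq 1$ non-amenable, weakly amenable, bi-exact groups, for instance non-elementary hyperbolic groups. Let $M=M(c,\alpha)$ be as above and assume that the skew product $\Gamma\car X\times K$ is strongly ergodic.

Then the Cartan subalgebras of $M$ are exactly the unitary conjugates of the algebras $L^\infty(X)\ovt A_0$, where $A_0$ is a weakly $\alpha$-invariant Cartan subalgebra of $R$.
\end{main}

The case of the trivial group $K$ complements \cite{Sp17}, where the failure of strong ergodicity is used to produce many Cartan subalgebras.

\begin{mcor}\label{E}
Let $\Gamma$ be as in Theorem \ref{D} and let $\Gamma\car (X,\mu)$ be a free strongly ergodic pmp action. Then every Cartan subalgebra of $(L^\infty(X)\rtimes\Gamma)\ovt R$ is unitarily conjugate to $L^\infty(X)\ovt A_0$, for some Cartan subalgebra $A_0\subset R$. In particular, this non-amenable McDuff factor has a unique Cartan subalgebra up to automorphism.
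\end{mcor}

\begin{remark}
The group measure space factor in Theorem \ref{C} is McDuff, and we do not claim that the Cartan subalgebras in Theorem \ref{A} come from free group actions. We leave open whether a full group measure space factor can have a tensor factor of type II$_1$ without Cartan subalgebras.
\end{remark}

{\bf Comments on the proof of Theorem \ref{A}.} We start from the mechanism of \cite[Section 3]{Dr19}. There, the results of \cite{PV11,PV12} locate a tensor factor inside a crossed product. Passing to relative commutants reverses the intertwining and locates an abelian algebra, over which one then disintegrates. We use this mechanism in its original form for part (3). We also apply it with a Cartan subalgebra $A\subset M(c,\alpha)$ in place of the tensor factor. The relation $A\prec L^\infty(X)\ovt R$ is reversed to $L^\infty(X)\prec A$, and disintegration gives a field of Cartan subalgebras of $R$, as it does in \cite{Sp17} when $\alpha$ is trivial.

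Three further ingredients are needed. First, strong ergodicity forces this field to be constant up to unitary conjugacy. To see this, we encode a Cartan subalgebra of $R$ by a state on a UHF algebra and compare such states on tails, as in R. Powers' criterion for quasi-equivalence \cite{Pw67}. This proves Theorem \ref{D}.

Second, we take $\alpha=\bigotimes_j\Ad\pi_j$, where the $\pi_j$ are irreducible representations of finite groups of pairwise coprime orders. We show that a weakly $\alpha$-invariant masa produces subgroups $L_j$ such that $\pi_j(L_j)$ has a non-zero joint eigenspace whose dimension is bounded independently of $j$.

Third, we use groups of central type constructed by E. Dade and published in \cite{KR03}. They have a non-monomial irreducible representation $\pi$. We show that the outer tensor power $\pi^{\boxtimes n}$ is monomial for even $n$, whereas for odd $n$ all the joint eigenspaces of all subgroups are large. This is the source of the parity condition.

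\section{Preliminaries}

\subsection{Terminology}\label{term}
All tracial von Neumann algebras $(M,\tau)$ have separable predual. We write $(M)_1$ for the unit ball and $\mathcal U(M)$ for the unitary group. For a von Neumann subalgebra $Q\subset M$, the symbols $E_Q$, $\mathcal N_M(Q)$ and $\langle M,e_Q\rangle$ stand for the trace preserving conditional expectation, the normalizer and the basic construction. A {\it masa} is a maximal abelian subalgebra. For subalgebras $A,A'\subset R$, we write $A\sim A'$ if they are unitarily conjugate. Two II$_1$ factors are {\it stably isomorphic} if one is isomorphic to an amplification of the other. Since Cartan inclusions can be amplified, having a Cartan subalgebra is invariant under stable isomorphism.

Every von Neumann algebra $A$ with $L^\infty(X)\subset A\subset L^\infty(X)\ovt R$ is the direct integral of a measurable field of subalgebras $A_x\subset R$, see \cite[Section IV.8]{Ta01}. If $A$ is a Cartan subalgebra, then so is almost every $A_x$. If $A_x\sim A'_x$ almost everywhere, then $A$ and $A'$ are conjugate by a unitary of $L^\infty(X)\ovt R$, by measurable selection \cite[Theorem 18.1]{Ke95}.

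A pmp action $\Gamma\car (Y,\nu)$ is {\it strongly ergodic} if $\|f_i-\int f_i\|_2\to0$ for every bounded sequence $f_i\in L^\infty(Y)$ which satisfies $\|f_i\circ g-f_i\|_2\to 0$ for all $g\in\Gamma$. If $\Gamma=\Gamma_1\times\dots\times\Gamma_n$ and $T\subset\{1,\dots,n\}$, then $\Gamma_T$ is the product of the $\Gamma_t$ with $t\in T$.

Representations of finite groups are unitary and finite dimensional, and $\boxtimes$ denotes their outer tensor product. A {\it joint eigenspace} of $\pi(L)$ is a non-zero space of the form $\{\xi\mid \pi(l)\xi=\theta(l)\xi\text{ for all }l\in L\}$, where $\theta:L\to\mathbb T$ is a homomorphism.

\subsection{Intertwining-by-bimodules}

\begin{theorem}[{\cite[Theorem 2.1]{Po03}}]\label{corner}
Let $P\subset pMp$ and $Q\subset M$ be von Neumann subalgebras of a tracial von Neumann algebra. The following conditions are equivalent.
\begin{enumerate}
\item One has $\theta(x)v=vx$ for all $x\in p_0Pp_0$, for some projections $p_0\in P$ and $q_0\in Q$, some normal unital $*$-homomorphism $\theta:p_0Pp_0\to q_0Qq_0$ and some non-zero partial isometry $v\in q_0Mp_0$.
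\item $L^2(M)p$ has a non-zero $Q$-$P$-subbimodule which is finitely generated as a left $Q$-module.
\item $pL^2(\langle M,e_Q\rangle)p$ has a non-zero $P$-central vector.
\end{enumerate}
\end{theorem}

These conditions are abbreviated as $P\prec_MQ$. The notation $P\prec_M^sQ$ means that $Pp'\prec_MQ$ for all non-zero projections $p'\in P'\cap pMp$. We will use the following known facts.

\begin{lemma}\label{facts}
Let $M$ be a tracial von Neumann algebra.
\begin{enumerate}
\item If $P,Q\subset M$ and $P\prec_MQ$, then $Q'\cap M\prec_MP'\cap M$ \cite[Lemma 3.5]{Va08}.
\item If $M$ is a II$_1$ factor and $A,A'$ are Cartan subalgebras with $A\prec_MA'$, then $A$ and $A'$ are unitarily conjugate \cite[Theorem A.1]{Po01}.
\item A Cartan subalgebra of $M$ is a Cartan subalgebra of every intermediate von Neumann algebra \cite{Dy63,Ao03}.
\item If $A\subset M$ is a masa, then every projection of $M$ is equivalent to a projection of $A$ \cite{Ka84}.
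\end{enumerate}
\end{lemma}

Consider a tracial crossed product $M=B\rtimes\Gamma$, with canonical unitaries $u_g$, where $\Gamma=\Gamma_1\times\dots\times\Gamma_n$. A bounded set $\mathcal V\subset M$ is {\it approximately contained} in $B\rtimes\Gamma_T$ if, for every $\varepsilon>0$, there is a finite set $F\subset\Gamma$ such that each element of $\mathcal V$ is at $\|\cdot\|_2$-distance at most $\varepsilon$ from the span of $\{Bu_g\mid g\in F\Gamma_T\}$. The next lemma collects Lemmas 2.3, 2.5, 2.7 and Proposition 2.6 of \cite{Va10}.

\begin{lemma}[\cite{Va10}]\label{approx}
In this setting, let $P\subset pMp$ be a von Neumann subalgebra.
\begin{enumerate}
\item If $\mathcal V$ is approximately contained in $B\rtimes\Gamma_T$, then so is $x\mathcal Vy$, for all $x,y\in M$.
\item $P\prec^s_MB\rtimes\Gamma_T$ if and only if $(P)_1$ is approximately contained in $B\rtimes\Gamma_T$.
\item If $P\prec_M^sB\rtimes\Gamma_T$ and $P\prec_M^sB\rtimes\Gamma_{T'}$, then $P\prec_M^sB\rtimes\Gamma_{T\cap T'}$.
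\item If $M$ is a factor, $P\subset M$ is regular and $P\prec_MB\rtimes\Gamma_T$, then $P\prec^s_MB\rtimes\Gamma_T$.
\end{enumerate}
\end{lemma}

\subsection{Relatively strongly solid groups}
Relative amenability is understood in the sense of \cite[Definition 2.2]{OP07}. The first part of the following statement is \cite[Theorem 1.4]{PV12}, and the second is its consequence \cite[Lemma 5.2]{KV15}.

\begin{theorem}[\cite{PV12,KV15}]\label{PV}
Let $M=Q\rtimes\Sigma$ be a tracial crossed product by a weakly amenable, bi-exact group $\Sigma$.
\begin{enumerate}
\item If $P\subset M$ is amenable relative to $Q$, then $P\prec_MQ$ or $\mathcal N_M(P)''$ is amenable relative to $Q$.
\item If $P_1,P_2\subset M$ commute, then $P_1\prec_MQ$ or $P_2$ is amenable relative to $Q$.
\end{enumerate}
\end{theorem}

We only use it through the next lemma. The proof of the second part is the argument of \cite[Remark 4.2]{Dr19}, with a base algebra which need not be abelian.

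\begin{lemma}\label{locate}
Let $\Gamma=\Gamma_1\times\dots\times\Gamma_n$ be as in Theorem \ref{D}, and let $M=B\rtimes\Gamma$ be a tracial crossed product which is a factor.
\begin{enumerate}
\item If $A\subset M$ is a Cartan subalgebra, then $A\prec_M^sB$.
\item If $M=P_1\ovt P_2$, then $P_i\prec_M^sB\rtimes\Gamma_{T_i}$ for $i=1,2$, for some partition $T_1\sqcup T_2=\{1,\dots,n\}$ into possibly empty sets.
\end{enumerate}
\end{lemma}

{\it Proof.} Put $Q_t=B\rtimes\Gamma_{\{1,\dots,n\}\setminus\{t\}}$, so that $M=Q_t\rtimes\Gamma_t$. Since $\Gamma_t$ is non-amenable, $M$ is not amenable relative to $Q_t$ \cite[Proposition 2.4]{OP07}. By Theorem \ref{PV}(1), every regular subalgebra $P\subset M$ which is amenable relative to $Q_t$ satisfies $P\prec_MQ_t$. This applies to $A$ for every $t$, and Lemma \ref{approx}(3),(4) gives (1).

For (2), let $T_2=\{t\mid P_1\prec_MQ_t\}$ and let $T_1$ be its complement. Both $P_1$ and $P_2$ are regular. For $t\in T_1$, Theorem \ref{PV}(2) and the previous paragraph give $P_2\prec_MQ_t$. We conclude again by Lemma \ref{approx}(3),(4).
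\hfill$\blacksquare$

\subsection{Groups of central type}\label{dade}
We recall Dade's groups from \cite[Section V]{KR03}. Let $q,p_1,p_2$ be distinct odd primes with $p_1\equiv p_2\equiv-1\pmod q$. Then $p_1,p_2>q$. Put $p_0=q$ and $d=p_0p_1p_2$.

Equip $V_0=\mathbb F_q^2$ with the form $\omega_0((a,b),(a',b'))=ab'-ba'$. In this subsection, $\mathbb F_r$ is the field with $r$ elements. For $i=1,2$, view $V_i=\mathbb F_{p_i^2}$ as a plane over $\mathbb F_{p_i}$. Fix a non-zero alternating form $\omega_i$ on it and an element $\zeta_i\in\mathbb F_{p_i^2}^\times$ of order $q$. Multiplication by $\gamma\in\mathbb F_{p_i^2}$ has determinant $\gamma^{p_i+1}$, so multiplication by $\zeta_i$ preserves $\omega_i$. Note that $\zeta_i^{p_i}=\zeta_i^{-1}\neq\zeta_i$, and hence $\zeta_i\notin\mathbb F_{p_i}$.

For $i=0,1,2$, the Heisenberg group $\Heis(V_i)$ is $V_i\times\mathbb F_{p_i}$ with the product $(v,t)(v',t')=(v+v',t+t'+\omega_i(v,v'))$. Define
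$$G=G(q,p_1,p_2)=\big(\Heis(V_1)\times\Heis(V_2)\big)\rtimes\Heis(V_0),$$
where $((a,b),t)$ multiplies the coordinate in $V_1$ by $\zeta_1^a$, multiplies the coordinate in $V_2$ by $\zeta_2^b$, and fixes the central coordinates. The subgroup $C=\mathbb F_{p_0}\times\mathbb F_{p_1}\times\mathbb F_{p_2}$ is central and cyclic of order $d$, and $G/C=(V_1\times V_2)\rtimes V_0$ has order $d^2$.

Part (1) of the next lemma, and the case $n=1$ of part (3), are essentially contained in \cite{KR03}. We include proofs of all parts.

\begin{lemma}\label{finite}
Let $\chi$ be a faithful character of $C$.
\begin{enumerate}
\item Up to equivalence, $G$ has a unique irreducible representation $\pi_\chi$ in which $C$ acts by $\chi$. It has dimension $d$, and $\Tr\pi_\chi(g)=0$ for $g\notin C$.
\item Some masa of $\mathbb M_d(\mathbb C)\otimes\mathbb M_d(\mathbb C)$ is normalized by $(\pi_\chi\boxtimes\pi_\chi)(G\times G)$.
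\item If $n$ is odd and $L<G^n$, then every joint eigenspace of $\pi_\chi^{\boxtimes n}(L)$ has dimension at least $q$.
\end{enumerate}
\end{lemma}

{\it Proof.} (1) By the finite Stone--von Neumann theorem, $\Heis(V_i)$ has a unique irreducible representation $W_i$ with central character $\chi|_{\mathbb F_{p_i}}$. It has dimension $p_i$ and its character vanishes off the center. For $i=1,2$, the class of $W_i$ is fixed by $\zeta_i$, so $W_i$ extends to $\Heis(V_i)\rtimes\mathbb Z/q\mathbb Z$, which is a quotient of $G$. Let $\pi_\chi$ be the tensor product of $W_0$ and of these two extensions.

If the image of $g\in G$ in $V_0$ is non-zero, then the factor $W_0$ gives $\Tr\pi_\chi(g)=0$. If this image is zero and $g\notin C$, then one of the other two factors does. Hence $\sum_g|\Tr\pi_\chi(g)|^2=d^3=|G|$, and $\pi_\chi$ is irreducible. It is unique because the summand of $\mathbb C[G]$ on which $C$ acts by $\chi$ has dimension $d^2$.

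(2) Choose $\gamma\in\mathbb F_{p_1^2}$ with $\gamma^{p_1+1}=-1$. Consider the maps
$$((a,b),t)\mapsto((a,-b),-t),\qquad (v,t)\mapsto(\gamma v,-t),\qquad (v,t)\mapsto(v^{p_2},-t)$$
of $\Heis(V_0)$, $\Heis(V_1)$ and $\Heis(V_2)$, respectively. Their linear parts have determinant $-1$, so they are automorphisms. Since $\zeta_2^{p_2}=\zeta_2^{-1}$, they combine to an automorphism $\beta$ of $G$ which inverts $C$. By (1), $\pi_\chi\circ\beta\cong\overline{\pi_\chi}$.

Thus, up to an automorphism of $G\times G$, the representation $\pi_\chi\boxtimes\pi_\chi$ is the one on the Hilbert space $\mathbb M_d(\mathbb C)$ given by $(g,h)\cdot\xi=\pi_\chi(g)\xi\pi_\chi(h)^*$. It permutes the $d^2$ lines $\mathbb C\pi_\chi(g)$, $g\in G/C$, which are orthogonal by (1). The projections onto these lines span the required masa.

(3) Let $\mathcal E$ be a joint eigenspace of $L$, with character $\theta$. As $C^n$ acts by scalars, we may replace $L$ by $LC^n$ without changing $\mathcal E$. Put $\bar L=L/C^n$. By (1),
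$$\dim\mathcal E=\frac1{|L|}\sum_{l\in L}\overline{\theta(l)}\Tr\pi_\chi^{\boxtimes n}(l)=\frac{d^n}{|\bar L|}.$$
So $\dim\mathcal E$ divides $d^n$. Since $q$ is the least prime divisor of $d$, it is enough to rule out that $|\bar L|=d^n$. Assume that this equality holds.

Put $L_i=\bar L\cap V_i^n$. For $i=1,2$, the Sylow subgroup $V_i^n$ of $(G/C)^n$ is normal, so $L_i$ is a Sylow $p_i$-subgroup of $\bar L$. After conjugating $L$, the same holds for $i=0$. Thus each $L_i$ has dimension $n$ over $\mathbb F_{p_i}$. If $v,v'\in L_i$, the commutator of their lifts to $L$ is $(2\omega_i(v_k,v'_k))_{k=1}^n\in C^n$. Since $\theta$ is trivial on commutators and agrees with $\chi^{\boxtimes n}$ on $C^n$, we get $\sum_k\omega_i(v_k,v_k')=0$. Therefore
\begin{equation}\label{lagr}
L_i=L_i^\perp\quad\text{in }(V_i^n,\omega_i^{\oplus n}),\text{ for }i=0,1,2.
\end{equation}

For a linear map $f:L_0\to\mathbb F_q$ and $i=1,2$, let $U_i(f)$ be the $\mathbb F_{p_i}[L_0]$-module $V_i$ on which $h\in L_0$ acts by $\zeta_i^{f(h)}$. It is self-dual, through $\omega_i$, and it is irreducible if $f\neq0$. Over $\mathbb F_{p_i^2}$ it splits into the characters $\zeta_i^{f}$ and $\zeta_i^{-f}$, and the Frobenius map identifies $U_i(f)$ with $U_i(-f)$. Hence $U_i(f)\cong U_i(f')$ if and only if $f'=\pm f$.

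Let $a_1,b_1,\dots,a_n,b_n$ be the coordinate functions of $V_0^n$, restricted to $L_0$. Then $V_1^n=\bigoplus_kU_1(a_k)$ and $V_2^n=\bigoplus_kU_2(b_k)$. For $i=1,2$, the subspace $L_i$ is a submodule, and \eqref{lagr} identifies $V_i^n/L_i$ with its dual. So every self-dual irreducible module occurs an even number of times in a composition series of $V_i^n$. It follows that, for every $f\neq0$,
\begin{equation}\label{parity}
|\{k\mid a_k=\pm f\}|\quad\text{and}\quad|\{k\mid b_k=\pm f\}|\quad\text{are even.}
\end{equation}

Since $n$ is odd, there is an index $k$ with $a_k=0$. Let $h\in V_0^n$ have $(0,1)$ in position $k$ and $0$ elsewhere. Then $h\in L_0^\perp=L_0$. We have $b_k(h)=1$ and $b_l(h)=0$ for $l\neq k$. This contradicts \eqref{parity} for $f=b_k$.
\hfill$\blacksquare$

\section{From Cartan subalgebras of crossed products to Cartan subalgebras of $R$}

In this section we prove Theorem \ref{D}. We begin with a rigidity property of fields of Cartan subalgebras. Its analogue for fields of automorphisms of $R$, taken modulo inner automorphisms, is proved in \cite{IS18}.

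\begin{proposition}\label{constant}
Let $\Gamma\car(Y,\nu)$ be a strongly ergodic pmp action of a countable group. Let $(A_y)_{y\in Y}$ be a measurable field of Cartan subalgebras of $R$ such that $A_{gy}\sim A_y$, for all $g\in\Gamma$ and almost all $y$.

Then there is a Cartan subalgebra $A_0\subset R$ such that $A_y\sim A_0$ for almost all $y$.
\end{proposition}

{\it Proof.} Write $R=\bar\otimes_{i\geq1}\mathbb M_2(\mathbb C)$. For $0\leq n<m\leq\infty$, let $\mathfrak A_{n,m}$ be the C$^*$-algebra generated by the tensor factors with index $n<i\leq m$, and put $\mathfrak D_{n,m}=\mathfrak A_{n,m}\otimes\mathfrak A_{n,m}^{\rm op}$. For a Cartan subalgebra $A\subset R$, the $R$-bimodule $\mathcal H_A=L^2(\langle R,e_A\rangle)$ is a representation of $\mathfrak D_{0,\infty}$. The cyclic unit vector $e_A$ defines the state
$$\varphi_A(a\otimes b^{\rm op})=\tau(E_A(a)b).$$
Let $\Delta_{n,m}(A,A')$ be the norm of the restriction of $\varphi_A-\varphi_{A'}$ to $\mathfrak D_{n,m}$. As $m\to\infty$, it increases to $\Delta_n(A,A'):=\Delta_{n,\infty}(A,A')$. All these quantities are measurable along the field $(A_y)$.

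{\bf Claim 1.} If $A\sim A'$, then $\Delta_n(A,A')\to0$. If $\Delta_n(A,A')<2$ for some $n$, then $A\sim A'$.

{\it Proof.} Let $A'=uAu^*$. Then $\varphi_{A'}$ is the vector state of $ue_Au^*\in\mathcal H_A$. For $v\in\mathcal U(\mathfrak A_{0,n})$, the vectors $ve_Av^*$ and $e_A$ define the same state on $\mathfrak D_{n,\infty}$. The distance in $\mathcal H_A$ between $ue_Au^*$ and $ve_Av^*$ is at most $2\|u-v\|_2$. Hence $\Delta_n(A,A')\leq4\|u-v\|_2$, which proves the first assertion.

Suppose that the representations $\mathcal H_A$ and $\mathcal H_{A'}$ of $\mathfrak D_{0,\infty}$ are disjoint. Then $1\oplus(-1)$ is in the center of the von Neumann algebra generated by $\mathfrak D_{0,\infty}$ on $\mathcal H_A\oplus\mathcal H_{A'}$. As $\mathfrak D_{0,\infty}$ is the tensor product of a matrix algebra and $\mathfrak D_{n,\infty}$, this center lies in the weak closure of $\mathfrak D_{n,\infty}$. Kaplansky's density theorem gives $\Delta_n(A,A')=2$ for all $n$.

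Thus, if $\Delta_n(A,A')<2$, there is a non-zero bounded $R$-bimodule map $\mathcal H_A\to\mathcal H_{A'}$. It sends $e_A$ to a non-zero $A$-central vector. So $A\prec_RA'$, and Lemma \ref{facts}(2) applies.
\hfill$\square$

{\bf Claim 2.} There are a finite set $F\subset\Gamma$ and $\kappa>0$ such that every measurable map $\xi$ from $Y$ to the unit sphere of a finite dimensional real Hilbert space satisfies
$$\iint\|\xi(y)-\xi(y')\|^2\,d\nu(y)\,d\nu(y')\leq\frac18+\kappa\sum_{g\in F}\int\|\xi(gy)-\xi(y)\|^2\,d\nu(y).$$

{\it Proof.} This is a standard Gaussian averaging argument. By strong ergodicity, there are $F$ and $\delta>0$ such that $\iint|f(y)-f(y')|^2\leq1/32$ whenever $f:Y\to\mathbb T$ is measurable and $\sum_{g\in F}\|f\circ g-f\|_2^2\leq\delta$. Hence, for every measurable $f:Y\to\mathbb T$,
$$\iint|f(y)-f(y')|^2\leq\frac1{32}+\frac4\delta\sum_{g\in F}\|f\circ g-f\|_2^2.$$
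Apply this to $f(y)=\exp(i\langle\gamma,\xi(y)\rangle)$, where $\gamma$ is a standard Gaussian vector. The expectation of $|f(y)-f(y')|^2$ is $2-2e^{-r^2/2}$, where $r=\|\xi(y)-\xi(y')\|\in[0,2]$. It lies between $r^2/4$ and $r^2$. The claim follows with $\kappa=16/\delta$.
\hfill$\square$

For $n<m<\infty$, let $\xi(y)$ be the square root of the density matrix of $\varphi_{A_y}$ on $\mathfrak D_{n,m}$. It is a unit vector for the Hilbert--Schmidt norm. The Powers--St{\o}rmer inequality \cite{PS70} and the Cauchy--Schwarz inequality give
$$\|\xi(y)-\xi(y')\|^2\leq\Delta_{n,m}(A_y,A_{y'})\leq2\|\xi(y)-\xi(y')\|.$$
Applying Claim 2 and letting $m\to\infty$, we obtain
$$\iint\Delta_n(A_y,A_{y'})^2\leq\frac12+4\kappa\sum_{g\in F}\int\Delta_n(A_{gy},A_y)\,d\nu(y).$$
By Claim 1 and dominated convergence, the right hand side is at most $1$ for large $n$. So there is $y_0\in Y$ such that $\Delta_n(A_y,A_{y_0})<2$ for all $y$ in a set $Y_0$ of positive measure. By Claim 1, $A_y\sim A_{y_0}$ on $Y_0$. The same then holds almost everywhere on $\Gamma Y_0$, which is conull by ergodicity.
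\hfill$\blacksquare$

\smallskip
{\it Proof of Theorem \ref{D}.} Put $Z=L^\infty(X)$ and $B=Z\ovt R$. Since $\Gamma\car X$ is free, we have $Z'\cap M=B$ and hence $B'\cap M=Z$. Since it is also ergodic, $M$ is a II$_1$ factor.

Let $A_0\subset R$ be a weakly $\alpha$-invariant Cartan subalgebra. Then $Z\ovt A_0$ is a Cartan subalgebra of $B=Z'\cap M$, and so it is a masa of $M$. For $g\in\Gamma$, almost all fibers of $\sigma_g(Z\ovt A_0)$ are unitarily conjugate to $A_0$. Hence there is $w_g\in\mathcal U(B)$ such that $w_gu_g$ normalizes $Z\ovt A_0$. Thus $Z\ovt A_0$ is a Cartan subalgebra of $M$.

Conversely, let $A\subset M$ be any Cartan subalgebra.

{\bf Claim 1.} There is $u\in\mathcal U(M)$ such that $uZu^*\subset A$.

{\it Proof.} Lemma \ref{locate}(1) gives $A\prec_MB$. Taking relative commutants, we get $Z\prec_MA$. Let $\mathcal X$ be the set of $x\in M$ for which there is a normal, possibly non-unital, $*$-homomorphism $\theta:Z\to A$ with $\theta(z)x=xz$ for all $z\in Z$. Then $\mathcal X\neq\{0\}$. Moreover, $\mathcal X$ is stable under left multiplication by $A$ and by $\mathcal N_M(A)$, and under right multiplication by $B$ and by the $u_g$.

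Let $e\in B$ and $f\in A$ be non-zero projections. Both $\mathcal N_M(A)$ and $\bigcup_gBu_g$ span weakly dense subspaces of the factor $M$. Therefore $\mathcal X$ contains a non-zero element $x=fxe$, and we may assume that its homomorphism $\theta$ takes values in $Af$. The polar part $v$ of $x$ satisfies $\theta(z)v=vz$. We have $v^*v\in Z'\cap M=B$ and $v^*v\leq e$, while $vv^*$ belongs to $\theta(Z)'\cap fMf$. The latter algebra contains $Af$ as a masa. By Lemma \ref{facts}(4), after multiplying $v$ on the left by a partial isometry of this algebra, we may assume that $vv^*\in Af$. Then $vZv^*=\theta(Z)vv^*\subset A$.

Take a maximal family of non-zero partial isometries $v_i$, with orthogonal initial projections and orthogonal final projections, such that $v_i^*v_i\in B$ and $v_iZv_i^*\subset A$. The projections $1-\sum v_i^*v_i\in B$ and $1-\sum v_iv_i^*\in A$ have the same trace, so they vanish by the previous paragraph. The unitary $u=\sum v_i$ satisfies $uzu^*=\sum v_izv_i^*\in A$ for all $z\in Z$.
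\hfill$\square$

We may thus assume that $Z\subset A$. Then $A\subset Z'\cap M=B$, and $A$ is a Cartan subalgebra of $B$ by Lemma \ref{facts}(3). We disintegrate it into Cartan subalgebras $A_x\subset R$.

{\bf Claim 2.} For every $g\in\Gamma$, we have $A_{gx}\sim\alpha_{c(g,x)}(A_x)$ for almost all $x$.

{\it Proof.} Put $A'=\sigma_g(A)$, whose fiber at $gx$ is $\alpha_{c(g,x)}(A_x)$. We must show that $A'_x\sim A_x$ almost everywhere. Let $\mathcal W<\mathcal N_M(A)$ be a countable subgroup which generates $M$. For $w\in\mathcal W$, put $b_w=E_B(wu_g^*)$. Then
$$b_w\sigma_g(a)=E_B(wau_g^*)=(waw^*)b_w,\quad\text{for all }a\in A.$$
Apply this to a countable dense subset of $(A)_1$. We find that, for almost every $x$, the closure of $A_xb_w(x)$ in $L^2(R)$ is an $A_x$-$A'_x$-bimodule. Since $u_g$ is in the $\|\cdot\|_2$-closed span of $\mathcal W$, the element $1$ is in the closed span of the $b_w$. So for almost every $x$, some $b_w(x)$ is non-zero. Hence $A'_x\prec_RA_x$, and Lemma \ref{facts}(2) applies.
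\hfill$\square$

By Claim 2, the field $(x,k)\mapsto\alpha_k^{-1}(A_x)$ over the skew product satisfies the hypothesis of Proposition \ref{constant}. We obtain a Cartan subalgebra $A_0\subset R$ such that $A_x\sim\alpha_k(A_0)$ for almost all $(x,k)$. By Fubini's theorem, the subgroup $\{k\in K\mid\alpha_k(A_0)\sim A_0\}$ has a conull coset, so it is equal to $K$. Thus $A_0$ is weakly $\alpha$-invariant and $A_x\sim A_0$ almost everywhere. Therefore $A$ is unitarily conjugate to $Z\ovt A_0$.
\hfill$\blacksquare$

\section{From weakly invariant masas to small eigenspaces}

We now give an obstruction to the existence of weakly invariant masas for product type actions. Such a masa need not be compatible with the given tensor product decomposition of $R$, so we work with the pure states that it defines. The way a subgroup is extracted from a gap, in Claim 3 below, is familiar from the stability theory of approximate group actions, compare \cite{BC20}.

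\begin{theorem}\label{obstruction}
Let $H_j$, $j\geq1$, be finite groups of pairwise coprime orders, and let $\rho_j:H_j\to\mathcal U(\mathcal H_j)$ be multiplicity free representations, infinitely many of which have dimension at least $2$. Let $\alpha=\bigotimes_j\Ad\rho_j$ be the associated action of $K=\prod_jH_j$ on $R=\bar\otimes_j\mathbb B(\mathcal H_j)$. Assume that $R$ has a weakly $\alpha$-invariant masa.

Then there is a constant $D_0$ with the following property. For all but finitely many $j$, there are a subgroup $L_j<H_j$ and an irreducible subrepresentation $\pi$ of $\rho_j$ such that $\pi(L_j)$ has a joint eigenspace of dimension at most $D_0$.
\end{theorem}

{\it Proof.} Let $A$ be a weakly $\alpha$-invariant masa and let $\mathfrak A\subset R$ be the C$^*$-algebra generated by the $\mathbb B(\mathcal H_j)$. The C$^*$-algebra generated by $E_A(\mathfrak A)$ is separable and weakly dense in $A$. Write it as $C(S)$, so that $A=L^\infty(S,\nu)$, where $\nu$ is given by the trace. For $s\in S$, define a state on $\mathfrak A$ by $\psi_s(a)=E_A(a)(s)$. All norms of functionals below are taken in $\mathfrak A^*$. We divide the proof into five claims.

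{\bf Claim 1.} There is a conull Borel set $S_0\subset S$ such that $\psi_s$ is pure for $s\in S_0$, and
\begin{equation}\label{isom}
\Big\|\int\psi_s\,d\lambda(s)\Big\|=\|\lambda\|
\end{equation}
for every finite signed Borel measure $\lambda$ on $S_0$. In particular, $\|\psi_s-\psi_{s'}\|=2$ for distinct $s,s'\in S_0$.

{\it Proof.} The representation of $\mathfrak A$ on $L^2(R)$ is the direct integral of the GNS representations of the $\psi_s$. The diagonal algebra is the right action of $A$, which is maximal abelian in the commutant of $\mathfrak A$. Hence almost all these representations are irreducible \cite[8.5.1]{Di77}.

Let $f\in C(S)$ be real with $\|f\|\leq1$. Choose $a_i\in(\mathfrak A)_1$ with $\sum_i\|a_i-f\|_2<\infty$. Then $\psi_s(a_i)\to f(s)$ for almost all $s$. Choose $S_0$ so that this convergence holds on $S_0$, for a countable norm dense set of such functions $f$. By dominated convergence, the left hand side of \eqref{isom} is at least $|\int f\,d\lambda|$ for each of them. This proves one inequality, and the other one is clear.
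\hfill$\square$

We write $m$ for the Haar probability measure of each compact group that occurs.

{\bf Claim 2.} There are $n\geq1$, a pure state $\psi$ of $\mathfrak A$, a Borel subset $\Theta$ of $K_0=\prod_{j>n}H_j$ with $m(\Theta)\geq3/4$, and a Borel map $\Theta\ni k\mapsto s(k)\in S_0$ such that
\begin{equation}\label{near}
\|\psi\circ\alpha_k-\psi_{s(k)}\|\leq\tfrac18,\quad\text{for all }k\in\Theta.
\end{equation}

{\it Proof.} The pairs $(u,k)$ with $u\alpha_k(A)u^*=A$ form a closed subgroup of the Polish group $\mathcal U(R)\rtimes K$. Its projection to $K$ is onto by assumption. A continuous surjective homomorphism of Polish groups is open \cite[Theorem 1.2.6]{BK96}. So there is $n$ such that every $k\in K_0$ belongs to such a pair with $\|u-1\|_2\leq1/32$.

Fix such a pair and put $\theta=\Ad(u)\circ\alpha_k$. Then $\theta$ commutes with $E_A$, and its restriction to $A$ has the form $f\mapsto f\circ\Phi$, for a measure preserving transformation $\Phi$ of $(S,\nu)$. For $a\in(\mathfrak A)_1$, we have
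$$\theta(a)-\alpha_k(a)=(u-1)\alpha_k(a)u^*+\alpha_k(a)(u-1)^*.$$
Put $b=E_A((u-1)(u-1)^*)$. The Cauchy--Schwarz inequality for $E_A$ gives $|E_A(a)\circ\Phi-E_A(\alpha_k(a))|\leq2b^{1/2}$. Since $\mathfrak A$ is separable,
$$\|\psi_s\circ\alpha_k-\psi_{\Phi(s)}\|\leq2b(s)^{1/2},\quad\text{for almost all }s.$$
As $\int b\,d\nu\leq1/1024$, the right hand side is at most $1/8$ on a set of measure at least $3/4$.

Consider the set of triples $(k,s,s')\in K_0\times S_0\times S_0$ with $\|\psi_s\circ\alpha_k-\psi_{s'}\|\leq1/8$. It is Borel, because this norm is a lower semicontinuous function of the triple. By Claim 1, $s'$ is determined by $(k,s)$. By the Lusin--Souslin theorem \cite[Section 15.A]{Ke95}, the projection of this set to $K_0\times S_0$ is Borel, and $s'$ is a Borel function on it. We have shown that its section over each $k$ has measure at least $3/4$. By Fubini's theorem, its section $\Theta$ over some $s_0\in S_0$ has measure at least $3/4$. Take $\psi=\psi_{s_0}$.
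\hfill$\square$

{\bf Claim 3.} The set $L=\{l\in K_0\mid\|\psi\circ\alpha_l-\psi\|\leq1/4\}$ is a closed subgroup. If $k,k'\in\Theta$ and $s(k)=s(k')$, then $k'k^{-1}\in L$. For $j>n$, the image of $L$ under the projection $K_0\to H_j$ is $L_j:=L\cap H_j$.

{\it Proof.} The function $\ell(l)=\|\psi\circ\alpha_l-\psi\|$ is symmetric, subadditive and lower semicontinuous. For $k,k'\in\Theta$, we have $\ell(k'k^{-1})=\|\psi\circ\alpha_{k'}-\psi\circ\alpha_k\|$. By \eqref{near} and Claim 1, this is at most $1/4$ if $s(k)=s(k')$, and at least $7/4$ otherwise. Since $m(\Theta)>1/2$, we have $\Theta\Theta^{-1}=K_0$. Thus $\ell$ takes no value in $(1/4,7/4)$, and $L$ is a closed subgroup.

Let $l=(l_i)_{i>n}\in L$. By coprimality, for each $N>j$ there is an integer $r_N$ which is congruent to $1$ modulo $|H_j|$ and to $0$ modulo $|H_i|$ for all other $i\leq N$. Then $l^{r_N}\to l_j$, so $l_j\in L$.
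\hfill$\square$

From now on we fix $j>n$, and we view $\mathbb B(\mathcal H_j)$ as a subalgebra of $\mathfrak A$.

{\bf Claim 4.} The projection $p$ onto some joint eigenspace of $\rho_j(L_j)$ satisfies $\psi(p)\geq3/4$.

{\it Proof.} Let $\mathfrak A$ act in the GNS representation of $\psi$, with cyclic unit vector $\xi$, and let $Q$ be the projection onto $\mathbb C\xi$. Since this representation is irreducible, for $l\in L_j$ the trace norm of $\rho_j(l)^*Q\rho_j(l)-Q$ equals $\ell(l)\leq1/4$. This difference is self-adjoint and has trace zero, so its operator norm is at most $1/8$. Therefore
$$\bar Q=\frac1{|L_j|}\sum_{l\in L_j}\rho_j(l)^*Q\rho_j(l)$$
is a positive operator of trace one with $\|\bar Q-Q\|\leq1/8$. Its largest eigenvalue is at least $7/8$, and hence is simple. Let $\eta$ be a corresponding unit eigenvector. Then $|\langle\xi,\eta\rangle|^2=\langle Q\eta,\eta\rangle\geq3/4$.

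As $\bar Q$ commutes with $\rho_j(L_j)$, the group $L_j$ acts on $\eta$ by a character. Let $p\in\mathbb B(\mathcal H_j)$ be the spectral projection of $\rho_j|_{L_j}$ for this character. Then $p\eta=\eta$, so $\psi(p)=\|p\xi\|^2\geq3/4$.
\hfill$\square$

Let $\pi_1,\dots,\pi_r$ be the irreducible subrepresentations of $\rho_j$ on which $p$ is non-zero. Let $z\in\mathbb B(\mathcal H_j)$ be the projection onto their sum. Then $z\geq p$ and $z$ is fixed by $K$. Consequently,
\begin{equation}\label{z}
\psi(\alpha_k(1-z))\leq\tfrac14,\quad\text{for all }k\in K.
\end{equation}
Put $D=\dim(\mathcal H_1\otimes\cdots\otimes\mathcal H_n)$, which does not depend on $j$.

{\bf Claim 5.} $[H_j:L_j]\leq8D\rank(z)$.

{\it Proof.} Write $K_0=H_j\times K'$. For $h\in H_j$, put $\Theta_h=\{k\in K'\mid hk\in\Theta\}$ and $m_h=m(\Theta_h)$. In each coset $L_jh$, choose an element for which $m_h$ is maximal, and let $I$ be the set of chosen elements. Then
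\begin{equation}\label{mass}
\sum_{h\in I}m_h\geq\frac1{|L_j|}\sum_{h\in H_j}m_h\geq\tfrac34[H_j:L_j].
\end{equation}
For $h\in I$, define two positive functionals of norm $m_h$ on $\mathfrak A$ by
$$\phi_h=\int_{\Theta_h}\psi\circ\alpha_{hk}\,dm(k),\qquad\phi'_h=\int_{\Theta_h}\psi_{s(hk)}\,dm(k).$$
By \eqref{near}, $\|\phi_h-\phi_h'\|\leq m_h/8$.

The analytic sets $s(h\Theta_h)$, $h\in I$, are pairwise disjoint by Claim 3. Hence the $\phi_h'$ are obtained by integrating $\psi_s$ against mutually singular measures on $S_0$. By \eqref{isom}, $\|\phi_h'-\phi_{h'}'\|=\|\phi_h'\|+\|\phi'_{h'}\|$ for distinct $h,h'\in I$. This means that the support projections $e_h\in\mathfrak A^{**}$ of the $\phi_h'$ are pairwise orthogonal.

We have $\phi_h(e_h)\geq7m_h/8$, and $\phi_h(1-z)\leq m_h/4$ by \eqref{z}. The triangle inequality in the GNS space of $\phi_h$ yields
\begin{equation}\label{lower}
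\phi_h(ze_hz)\geq\big(\phi_h(e_h)^{1/2}-\phi_h(1-z)^{1/2}\big)^2\geq\Big(\sqrt{\tfrac78}-\tfrac12\Big)^2m_h\geq\frac{m_h}6.
\end{equation}

We next dominate all the $\phi_h$ by a single functional. Write $\mathfrak A=\mathfrak F\otimes\mathfrak A_0$, where $\mathfrak F=\mathbb B(\mathcal H_1\otimes\cdots\otimes\mathcal H_n\otimes\mathcal H_j)$ and $\mathfrak A_0$ is generated by the remaining tensor factors. Averaging over $K'$ is a conditional expectation $E$ from $\mathfrak A_0$ onto $\mathfrak Z=\bigotimes_{i>n,\,i\neq j}\rho_i(H_i)'$. The algebra $\mathfrak Z$ is abelian, because the $\rho_i$ are multiplicity free. A positive matrix is bounded above by its non-normalized trace. Applying this pointwise on the spectrum of $\mathfrak Z$, we get
$$(\id\otimes E)(a)\leq1\otimes(\Tr\otimes E)(a),\quad\text{for all positive }a\in\mathfrak A.$$
The right hand side is fixed by $H_j$. So the positive functional $\Omega(a)=\psi(1\otimes(\Tr\otimes E)(a))$ satisfies
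$$\phi_h\leq\psi\circ\alpha_h\circ(\id\otimes E)\leq\Omega,\quad\text{for all }h\in I.$$
Together with \eqref{mass} and \eqref{lower}, this gives
$$\tfrac18[H_j:L_j]\leq\sum_{h\in I}\phi_h(ze_hz)\leq\sum_{h\in I}\Omega(ze_hz)\leq\Omega(z)=D\rank(z),$$
as claimed.
\hfill$\square$

Let $\mu_i\geq1$ be the rank of $p$ on the space of $\pi_i$. It is the dimension of a joint eigenspace of $\pi_i(L_j)$. By Frobenius reciprocity, $\pi_i$ occurs $\mu_i$ times in the representation of $H_j$ induced from the character found in Claim 4. Since the $\pi_i$ are pairwise inequivalent, Claim 5 gives
$$\sum_i\mu_i\dim\pi_i\leq[H_j:L_j]\leq8D\sum_i\dim\pi_i.$$
Hence some $\mu_i$ is at most $D_0=8D$.
\hfill$\blacksquare$

\section{Proofs of the main results}

We first fix the data for the examples. In this section, $\mathbb F_2$ is the free group on two generators.

By Dirichlet's theorem, we can choose triples $(q_j,p_{1,j},p_{2,j})$, $j\geq1$, as in Section \ref{dade}, with $q_j$ larger than $2^j$ and than all the primes in the earlier triples. The groups $G_j=G(q_j,p_{1,j},p_{2,j})$ have pairwise coprime orders $d_j^3$. For each $j$, let $\pi_j$ be one of the representations of dimension $d_j$ given by Lemma \ref{finite}(1). Put $K=\prod_jG_j$.

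Let $X=\{x\in K^{\mathbb F_2}\mid x_e=1\}$, with the product of the Haar measures. Define an action $\mathbb F_2\car X$ and a cocycle $c:\mathbb F_2\times X\to K$ by
$$(gx)_h=x_{g^{-1}h}\,x_{g^{-1}}^{-1},\qquad c(g,x)=x_{g^{-1}}.$$
The map $(x,k)\mapsto(x_hk)_{h\in\mathbb F_2}$ is a measure preserving isomorphism from the skew product onto the Bernoulli shift $\mathbb F_2\car K^{\mathbb F_2}$. In particular, $\mathbb F_2\car X$ is pmp and ergodic. It is also free. Indeed, if $g\neq e$ and $h\notin\{e,g^{-1}\}$, then $x_h$ has a non-atomic distribution and is independent of $(gx)_h$.

The representation of $\mathbb F_2$ on $L^2(K^{\mathbb F_2})\ominus\mathbb C1$ is a multiple of the regular representation, so it has spectral gap. Integrating one coordinate at a time, we see that the product action $\mathbb F_2^n\car(X\times K)^n$ has spectral gap as well, for every $n\geq 1$. Hence it is strongly ergodic.

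For an infinite set $J\subset\mathbb N$, let $\alpha^J=\bigotimes_{j\in J}\Ad\pi_j$ be the action of $K$ on $R_J=\bar\otimes_{j\in J}\mathbb M_{d_j}(\mathbb C)\cong R$. We define
$$M_J=M(c,\alpha^J)=(L^\infty(X)\ovt R_J)\rtimes\mathbb F_2.$$

\begin{lemma}\label{full}
Every finite tensor product of factors of the form $M_J$ is full.
\end{lemma}

{\it Proof.} Tensor products of full II$_1$ factors are full \cite[Corollary 2.3]{Co76}, so it suffices to treat $M_J$. Put $B=L^\infty(X)\ovt R_J$. Let $y_i=\sum_gy_{i,g}u_g$ be a bounded central sequence. The functions $g\mapsto\|y_{i,g}\|_2$ in $\ell^2(\mathbb F_2\setminus\{e\})$ are asymptotically invariant under conjugation. As $\mathbb F_2$ is not inner amenable, they tend to $0$. So we may assume that $y_i\in B$.

Define an isometry $\Psi:L^2(B)\to L^2(X\times K)\otimes L^2(R_J)$ by $\Psi(f)(x,k)=(\alpha^J_k)^{-1}(f(x))$. It is $\mathbb F_2$-equivariant, where $\mathbb F_2$ acts trivially on $L^2(R_J)$. Since the $\pi_j$ are irreducible, $\alpha^J$ fixes only the scalars. Hence the integral of $\Psi(f)$ over $X\times K$ is $\tau(f)1$. The spectral gap of the Bernoulli shift now gives $\|y_i-\tau(y_i)1\|_2\to0$.
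\hfill$\blacksquare$

\smallskip
{\it Proof of Theorem \ref{A}.} Put $\Gamma=\mathbb F_2^n$. Then $M=M(c^{\times n},\alpha)$, where $c^{\times n}:\Gamma\times X^n\to K^n$ is the product cocycle and $\alpha$ is the product action of $K^n$ on $R_{J_1}\ovt\cdots\ovt R_{J_n}$. Theorem \ref{D} applies to this factor. Let $n_j=|\{t\mid j\in J_t\}|$. After regrouping the tensor factors, $\alpha$ is the composition of the quotient map $K^n\to\prod_jG_j^{n_j}$ with the action
$$\bigotimes_j\Ad\pi_j^{\boxtimes n_j}\quad\text{on}\quad\bar\otimes_j\,\mathbb M_{d_j}(\mathbb C)^{\otimes n_j}.$$

(1) Assume that $n_j$ is odd for only finitely many $j$. For even $n_j$, Lemma \ref{finite}(2) gives a masa $A_j\subset\mathbb M_{d_j}(\mathbb C)^{\otimes n_j}$ which is normalized by $\pi_j^{\boxtimes n_j}(G_j^{n_j})$. For odd $n_j$, take any masa $A_j$. Then $A_0=\bar\otimes_jA_j$ is a Cartan subalgebra. Each $\alpha_k(A_0)$ is the conjugate of $A_0$ by a unitary supported on the finitely many positions with $n_j$ odd. By Theorem \ref{D}, $M$ has a Cartan subalgebra.

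Conversely, assume that $M$ has a Cartan subalgebra. Theorem \ref{D} gives a weakly $\alpha$-invariant masa. We apply Theorem \ref{obstruction} to the groups $H_j=G_j^{n_j}$ and the irreducible representations $\pi_j^{\boxtimes n_j}$. By Lemma \ref{finite}(3), we get $q_j\leq D_0$ for all large $j$ with $n_j$ odd. Since $q_j\to\infty$, only finitely many $n_j$ are odd.

(2) Identify $R$ with a second copy of $\bar\otimes_j\mathbb M_{d_j}(\mathbb C)^{\otimes n_j}$. Then $M\ovt R=M(c^{\times n},\alpha\otimes\id)$. By Lemma \ref{finite}(2), each $\mathbb M_{d_j}(\mathbb C)^{\otimes2n_j}$ has a masa which is invariant under $G_j^{n_j}\times G_j^{n_j}$, and in particular under $G_j^{n_j}\times\{e\}$. The tensor product of these masas is an $(\alpha\otimes\id)$-invariant Cartan subalgebra, and Theorem \ref{D} applies.

(3) We adapt the proof of \cite[Theorem 3.1(2)]{Dr19}. Write $M=B\rtimes\Gamma$, where $B=\bar\otimes_t(L^\infty(X)\ovt R_{J_t})$ is amenable. Lemma \ref{locate}(2) gives a partition with $P_i\prec_M^sB\rtimes\Gamma_{T_i}$. Since $M$ is full, so are $P_1$ and $P_2$. In particular they are non-amenable, and so $T_1$ and $T_2$ are non-empty.

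Put $M_1=\bar\otimes_{t\in T_1}M_{J_t}$, $Z_2=L^\infty(X^{T_2})$ and
$$N=B\rtimes\Gamma_{T_1}=M_1\ovt Z_2\ovt\big(\bar\otimes_{t\in T_2}R_{J_t}\big).$$
By freeness, $Z_2'\cap M=N$ and $N'\cap M=Z_2$. From $P_1\prec_MN$ and Lemma \ref{facts}(1), we get $Z_2\prec_MP_2$. Take projections $p\in Z_2$ and $f\in P_2$, a normal unital $*$-homomorphism $\theta:Z_2p\to fP_2f$, and a non-zero partial isometry $v\in fMp$ with $\theta(a)v=va$ for all $a\in Z_2p$.

Put $Q=\theta(Z_2p)'\cap fP_2f$. The relative commutants of $Z_2p\subset pMp$ and of $\theta(Z_2p)\subset fMf$ are $Np$ and $P_1\ovt Q$. Hence $e=v^*v\in N$, $vv^*\in P_1\ovt Q$, and $\Ad v$ is an isomorphism between the corresponding corners. By comparing center-valued traces in $P_1\ovt Q$, we find non-zero projections $r\in P_1$ and $z\in\mathcal Z(Q)$ such that $r\otimes z$ is equivalent to a subprojection of $vv^*$. After multiplying $v$ on the left by a partial isometry of $P_1\ovt Q$, we may assume that $vv^*=r\otimes z$. Then
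\begin{equation}\label{split}
v(eNe)v^*=rP_1r\ovt Qz.
\end{equation}

The unit ball of $r\otimes Qz$ is contained both in $v(N)_1v^*$ and in $r(P_2)_1$. By Lemma \ref{approx}, we get $r\otimes Qz\prec_M^sB\rtimes\Gamma_{T_i}$ for $i=1,2$, and therefore $r\otimes Qz\prec_MB$. So a non-zero corner of $Qz$ is amenable. After decreasing $z$ and cutting $v$ accordingly, we may assume that $Qz$ is amenable.

Now tensor \eqref{split} with $R$ and disintegrate over the center. On the left, almost every fiber is a non-zero corner of $M_1\ovt R$ tensored with $R$, so it is isomorphic to $M_1\ovt R$. On the right, almost every fiber is the tensor product of $rP_1r$, an amenable finite factor and $R$. By Connes' theorem \cite{Co76}, it is isomorphic to $P_1\ovt R$. Uniqueness of the central decomposition \cite[Theorem IV.8.23]{Ta01} gives $M_1\ovt R\cong P_1\ovt R$.

By \cite[Theorem 5.1]{Po06}, two full II$_1$ factors whose tensor products with $R$ are isomorphic are stably isomorphic. Thus $P_1$ is stably isomorphic to $M_1$. The argument for $P_2$ is symmetric.

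Finally, the case $n=1$ of (3) shows that each $M_J$ is prime, and it is full by Lemma \ref{full}.
\hfill$\blacksquare$

\smallskip
{\it Proof of Corollary \ref{B}.} For (1), take $M=M_{\mathbb N}$. For (2), take disjoint infinite sets $J_1,\dots,J_{n-1}$, let $J_n$ be their union, and put $M=M_{J_1}\ovt\cdots\ovt M_{J_n}$. The symmetric difference of all $n$ sets is empty, whereas that of any non-empty proper subfamily is infinite. The conclusion follows from parts (1) and (3) of Theorem \ref{A}.
\hfill$\blacksquare$

\smallskip
{\it Proof of Theorem \ref{C}.} The action that we use is modeled on the example of A. Connes and V. Jones \cite{CJ82}. Put $\Lambda=\bigoplus_jG_j<K$ and $Y=X\times K$, and define
$$(g,\lambda)(x,k)=(gx,c(g,x)k\lambda^{-1}).$$
This action of $\mathbb F_2\times\Lambda$ is pmp. It is free because $\mathbb F_2\car X$ and $\Lambda\car K$ are free, and it is ergodic because its restriction to $\mathbb F_2$ is. Let $N$ be the associated group measure space factor.

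We have $L^\infty(K)\rtimes\Lambda=\bar\otimes_j\mathbb B(\ell^2(G_j))$. Left translation by $K$ commutes with the action of $\Lambda$. It induces the action $\beta=\bigotimes_j\Ad\lambda_j$ on this factor, where $\lambda_j$ is the left regular representation of $G_j$. Therefore $N=M(c,\beta)$.

Let $\rho_j=\bigoplus_\chi\pi_\chi$, where $\chi$ runs over the faithful characters of the central subgroup $C<G_j$. This representation is multiplicity free. Let $z_j\in\mathbb B(\ell^2(G_j))$ be the projection onto the sum of the corresponding isotypic components of $\lambda_j$. On the range of $z_j$, the representation $\lambda_j$ is equivalent to $\rho_j\otimes1_{d_j}$. The normalized trace of $z_j$ is
$$\Big(1-\frac1{q_j}\Big)\Big(1-\frac1{p_{1,j}}\Big)\Big(1-\frac1{p_{2,j}}\Big).$$
Since all three primes exceed $2^j$, the projection $z=\bigotimes_jz_j$ is non-zero. It is fixed by $\beta$. The restriction of $\beta$ to the corner defined by $z$ is conjugate to $\alpha\otimes\id_R$, where $\alpha=\bigotimes_j\Ad\rho_j$. With $P=M(c,\alpha)$, we obtain $zNz\cong P\ovt R$. All amplifications of $R$ are isomorphic to $R$, so $N\cong P\ovt R$.

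If $P$ had a Cartan subalgebra, then Theorem \ref{D} would give a weakly $\alpha$-invariant masa. Theorem \ref{obstruction} and the case $n=1$ of Lemma \ref{finite}(3) would then imply that $q_j\leq D_0$ for all large $j$, which is false.
\hfill$\blacksquare$

\smallskip
{\it Proof of Corollary \ref{E}.} The first assertion is Theorem \ref{D} for $K=\{e\}$. The second follows because any two Cartan subalgebras of $R$ are conjugate by an automorphism of $R$ \cite{CFW81}.
\hfill$\blacksquare$

\end{document}
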